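\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\GPE}{|\mathrm{GPE}|^2_{\pm}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{\textbf{On the Hardness of Logarithmic-Depth BosonSampling}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
BosonSampling is the task of sampling the output of $k$ photons sent through a linear-optical network on $n$ modes. Aaronson and Arkhipov (Theory of Computing, 2013) showed that approximate BosonSampling is classically hard, assuming two conjectures on Gaussian permanents. Their proof hides a Gaussian matrix inside a Haar-random network, and such a network has depth $\Omega(k)$. Since photon loss compounds with depth, a basic question is whether the same conjectures give hardness for random networks of logarithmic depth.

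We answer this question affirmatively:
\begin{itemize}
\item A random network of depth $O(\log n)$, namely the parallel Kac walk, hides Gaussian matrices. Once $n\ge Ck^2\log^2 n$ (and $k\ge\log n$), a random $k\times k$ block is, after rescaling, within total variation distance $O(k^2/n)$ of a matrix of independent Gaussians. The depth is optimal up to a constant, and the number of modes up to logarithmic factors.
\item Consequently, an efficient classical sampler that is accurate on average over these networks would collapse the polynomial hierarchy, under the original conjectures and no others.
\end{itemize}

As applications, we obtain the same results for a network of depth $2\log_2 n$ made of two Hadamard transforms and, when $n\gg k^4$, for butterfly networks with independent random gates. The proof starts from the burn-in idea of Pillai, Smith and Vaikuntanathan (arXiv, 2026), which we apply from both ends of the network.
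\end{abstract}

\section{Introduction}

Aaronson and Arkhipov~\cite{AA13} proposed the following experiment as a test of quantum advantage. There are $n$ optical modes, with $n$ even. A \emph{layer} pairs up the modes and applies a $2\times2$ unitary, called a \emph{gate}, to each pair. A \emph{network of depth $T$} is a product
\[
U=V_TV_{T-1}\cdots V_1\in\mathrm U(n)
\]
of $T$ layers. One photon enters each mode of a set $I$ of size $k$, and all modes are measured at the output. The photons are found in a given set $S$ of $k$ distinct modes with probability
\begin{equation}\label{EqPer}
p_U(S)=|\Per U_{S,I}|^2,
\end{equation}
where $U_{S,I}$ is the block with rows $S$ and columns $I$. Sampling from the output distribution $p_U$ is called \emph{BosonSampling}.

The evidence that this is classically hard, even approximately, rests on the \emph{hiding} property: if $U$ is Haar-distributed and $n$ is large compared with $k$, then $\sqrt n\,U_{S,I}$ is close in total variation to a Gaussian matrix. A Gaussian matrix can then be planted in $U$ at a location that a classical sampler cannot detect. With an $\mathsf{NP}$ oracle, the sampler can be used to estimate the permanent of that matrix, a problem conjectured to be $\#\mathsf P$-hard.

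\paragraph{Previous Work on Depth.}
Hiding was proved in \cite{AA13} for $n\gg k^5\log^2k$. It holds for Haar matrices as soon as $n\gg k^2$, by work of Jiang~\cite{Jia06,Jia09}. It was also shown in \cite{AA13} that the $k$ relevant columns of $U$ can be realized in depth $O(k\log n)$. Little can be saved while keeping Haar measure: these columns have at least $nk$ real degrees of freedom, and a layer has only $2n$.

This is a serious restriction. If every layer loses a fixed fraction of the light, then networks deeper than a large multiple of $\log n$ can be simulated classically~\cite{GRS19}. Several papers have therefore sought hardness at small depth. Brod~\cite{Bro15} proved that \emph{exact} sampling is hard at constant depth, by a postselection argument that does not tolerate error in total variation. Go, Oh, Jiang and Jeong~\cite{GOJJ24} proposed random networks of logarithmic depth on the hypercube and gave numerical evidence that they resemble Haar networks. Go, Oh and Jeong~\cite{GOJ24} then proved average-case hardness of estimating output probabilities at logarithmic depth. The precision in their theorem is finer than a sampler provides, so hardness of sampling requires a new conjecture about shallow networks. To our knowledge, hiding has not been proved for networks of independent random gates at any depth $o(k)$.

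\paragraph{Our First Result.}
The simplest random network uses independent uniform matchings and independent Haar gates. It is a version of the parallel Kac walk of \cite{LQS24}, and we call it the \emph{Kac network}.

\begin{theorem}[Informal]
If $k\ge\log n$ and $n\gg k^2\log^2n$, then a random $k\times k$ block of a Kac network of depth $60\log n$, multiplied by $\sqrt n$, is within total variation distance $O(k^2/n)$ of a Gaussian matrix.
\end{theorem}

Theorem~\ref{ThmHiding} is the formal version, and Section~\ref{SecBlocks} contains the proof. No network of depth below $\log_2n-O(1)$ can hide, and at logarithmic depth one needs $n=\Omega(k^2/\log n)$; see Remark~\ref{RemOptimal}. Our condition on $n$ misses the Haar threshold by a factor of $\log^2n$.

\paragraph{Hardness and Our Main Result.}
Closeness in total variation is enough to run the reduction of \cite{AA13}, because the $\mathsf{NP}$ oracle can also find a network containing a prescribed block.

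\begin{theorem}[Informal]
Under the conjectures of Aaronson and Arkhipov, no polynomial-time classical algorithm approximately samples the output of a typical Kac network of depth $60\log n$, unless the polynomial hierarchy collapses.
\end{theorem}

The formal statement, Theorem~\ref{ThmMain}, is an unconditional reduction and is proved in Section~\ref{SecMain}. As in \cite{AA13}, it concerns the lossless experiment.

\paragraph{Broader Perspective: Pseudo-Mixing in Total Variation.}
Pillai, Smith and Vaikuntanathan~\cite{PSV26} use the term \emph{pseudo-mixing} for the fact that Kac's walk can stand in for Haar measure long before it mixes. They prove that $k$ columns mix in about $nk$ steps, and deduce that low-degree polynomials cannot tell a short walk from a Haar matrix. Their key observation is that the progress made by one step is governed by the largest row norm of the $n\times k$ matrix of columns, and that all rows become short after a burn-in of $O(n\log n)$ steps, \emph{whatever the value of $k$}. We build on this in two ways.
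\begin{itemize}
\item \textbf{Two-sided burn-in.} We run the burn-in forward from the inputs and backward from the outputs. The relevant small parameter becomes a product of two row norms, and one further layer of randomness replaces the contraction phase of depth $k$.
\item \textbf{Arbitrary tests.} The conclusion covers every measurable function of a block with $n/\mathrm{polylog}(n)$ entries, although the whole network has only $O(n\log n)$ parameters.
\end{itemize}

\subsection{Applications}

\paragraph{Structured Networks.}
Our central limit theorem needs only two simple properties of each half of the network. In Section~\ref{SecStructured} we apply it to two Hadamard transforms joined by a random wiring and random phases. This has depth $2\log_2n$, essentially twice the lower bound. We also prove hiding for the fixed hypercube (butterfly) wiring of \cite{GOJJ24} when $n\gg(k+\log n)^4$, which includes the range treated in \cite{AA13}.

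\paragraph{Squeezed Inputs.}
In Gaussian boson sampling~\cite{HKS17}, the relevant matrix is $U_{S,I}U_{S,I}^{\top}$. Applying a function cannot increase total variation distance. So our theorems give hiding for that model too, when there are at most $k$ squeezed inputs and at most $k$ detected photons.

\subsection{Other Related Work}

Chen, Qin, Song, Yao and Zhao~\cite{CQS26} recently proved total variation mixing of $k$ columns of the parallel Kac walk. This implies hiding, but necessarily at depth $\Omega(k)$. Bouland et al.~\cite{BBD23} reduce the number of modes rather than the depth, and work with non-Gaussian permanents. The sign and permutation symmetries of Kac's walk were used for dimension reduction in \cite{JPS22}. Products of two orthogonal matrices around a random permutation are studied for the same purpose in \cite{Chi26}.

Several of our tools are adapted from earlier work. The one-column coupling is from \cite{PS17}; its parallel form is in \cite{LQS24}. Replacing the future of a sum by a Gaussian with the remaining covariance is a standard form of Lindeberg's method, as in \cite{Bol82}. Hilbert--Schmidt norms of moment tensors are used in \cite{Bon20}. Gaining one derivative from each independent summand is familiar from work on Fisher information~\cite{Sta59,BCG14}. A Malliavin-type argument based on matrix concentration was applied to the full Kac walk in \cite{PS26}.

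\paragraph{Statement of AI Use.}
This paper was written by an AI system.

\paragraph{Guide to the Paper.}
Section~\ref{SecOverview} has definitions, formal statements and a sketch. Section~\ref{SecBlocks} proves hiding, Section~\ref{SecMain} proves hardness, and Section~\ref{SecStructured} treats structured networks. The burn-in and smoothing estimates are proved in Appendices~\ref{AppBurn} and~\ref{AppSmooth}.

\section{Technical Overview}\label{SecOverview}

\subsection{Hiding, Samplers and Gaussian Permanents}

Logarithms are natural unless a base is shown. The letters $C,c$ denote positive universal constants that may change between occurrences, and
\[
\bar k=k+\log n.
\]
We regard $I$ and $S$ as ordered $k$-tuples of distinct modes. Let $\gamma_k$ be the law of a $k\times k$ matrix of independent standard complex Gaussians, normalized by $\E|g|^2=1$.

\begin{defn}[Hiding]
A random network $U$ with input $I$ \emph{hides with error $\tau$} if $\TV(\sqrt n\,U_{S,I},\gamma_k)\le\tau$ for an independent, uniformly random $S$.
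\end{defn}

A Haar gate can be written as
\[
e^{2\pi\mathrm i\theta_0}\begin{pmatrix}\sqrt s\,e^{2\pi\mathrm i\theta_1}&\sqrt{1-s}\,e^{2\pi\mathrm i\theta_2}\\-\sqrt{1-s}\,e^{-2\pi\mathrm i\theta_2}&\sqrt s\,e^{-2\pi\mathrm i\theta_1}\end{pmatrix}
\]
with $s,\theta_0,\theta_1,\theta_2$ independent and uniform in $[0,1)$. A \emph{description} of a network lists its matchings and gives these four numbers to $n^2$ binary digits for each gate. Truncating a Kac network gives a uniformly random description.

\begin{defn}[Classical Sampler]
A \emph{sampler} is a classical randomized algorithm that receives a description of $U$ and parameters $k,\beta$, runs in time $\mathrm{poly}(n,1/\beta)$, and outputs a measurement outcome. Call its output law $q_U$. Its \emph{average error} is $\E\,\TV(q_U,p_U)$, where $I=(1,\dots,k)$ and the description is uniform among those of depth $\lceil60\log n\rceil$.
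\end{defn}

\begin{defn}[Gaussian Permanent Estimation \cite{AA13}]
The problem $\GPE$ is the following. Given $G\sim\gamma_k$ and $\varepsilon,\eta>0$, estimate $|\Per G|^2$ to within $\pm\varepsilon k!$, with probability at least $1-\eta$, in time $\mathrm{poly}(k,1/\varepsilon,1/\eta)$.
\end{defn}

It is shown in \cite{AA13} that the Permanent-of-Gaussians Conjecture and the Permanent Anti-Concentration Conjecture together make $\GPE$ $\#\mathsf P$-hard. A randomized algorithm for it with an $\mathsf{NP}$ oracle would then give $\mathsf P^{\#\mathsf P}=\mathsf{BPP}^{\mathsf{NP}}$ and collapse the polynomial hierarchy.

\subsection{Statements of Main Theorems}

Both theorems concern the range
\begin{equation}\label{EqRange}
n\ge C_*\,\bar k^{2}\log^2n,
\end{equation}
where $C_*$ is a sufficiently large universal constant.

\begin{theorem}\label{ThmHiding}
Assume \eqref{EqRange} and let $T\ge60\log n$. For every input $I$, the Kac network of depth $T$ hides with error $C\bar k^2/n$. The same bound holds for every fixed $S$ disjoint from $I$.
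\end{theorem}

\begin{theorem}\label{ThmMain}
For every sampler there is a randomized algorithm with an $\mathsf{NP}$ oracle, running in time $\mathrm{poly}(n,1/\beta)$, with the following property. Suppose that \eqref{EqRange} holds, that $2^{-n/2}\le\beta<1$, and that the sampler has average error at most $\beta$ for the parameters $(n,k,\beta)$. Then, for every $\varepsilon\in(0,1)$, the output of the algorithm on input $G\sim\gamma_k$ is within $\varepsilon k!$ of $|\Per G|^2$, except with probability
\[
C\Big(\frac{\bar k^2}{n}+\frac\beta\varepsilon\Big).
\]
In particular, if some sampler has average error at most $\beta$ for all such $(n,k,\beta)$, then $\GPE\in\mathsf{FBPP}^{\mathsf{NP}}$.
\end{theorem}

\begin{remark}\label{RemOptimal}
Consider any distribution on networks of depth $T$. Each column has at most $2^T$ nonzero entries, so the hiding error is at least $1-2^T/n$. Also, for each of the finitely many choices of matchings and of $S$, the block is a smooth function on a manifold of dimension $2nT$. If $nT<k^2$, it lies in a null subset of $\C^{k\times k}$, and the hiding error is $1$.
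\end{remark}

\subsection{Proof Sketches}

Cut the network in the middle. Let $x_i\in\C^k$ list the amplitudes from the inputs to the middle mode $i$, and let $y_i\in\C^k$ list those from $i$ to the outputs. Haar gates absorb phases, so the rescaled block has the law of $\sqrt n\sum_i\xi_i\,y_i\otimes x_i$ with independent uniform phases $\xi_i$. After burn-in, each summand has squared norm $O(\bar k^2/n)$.

It is tempting to condition on all the $x_i,y_i$ and apply a central limit theorem. This cannot reach $n\approx k^2$: the conditional covariance differs from the identity by about $k^2/\sqrt n$ in Hilbert--Schmidt norm, which forces $n\gg k^4$. There is a second difficulty. The number of summands barely exceeds the dimension $k^2$, and each summand is supported on a circle, so there is little smoothness to work with. We proceed as follows.
\begin{enumerate}
\item We show that burn-in makes the $x_i$ short and nearly orthogonal, and likewise the $y_i$ (Lemma~\ref{LemBurn}).
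\item We use the symmetry of the Kac network to pair the $x_i$ with the $y_j$ by a uniform permutation. Averaged over this permutation, the covariance is exactly the identity.
\item We reveal the pairs one at a time, replacing the unrevealed part by a Gaussian (Proposition~\ref{PropReplace}). The error in a step is the norm of an \emph{averaged} moment tensor. Near-orthogonality makes this smaller than the average of the norms by a factor of about $k^2$.
\item We obtain the smoothness needed in each step from the Gaussian part in the first half of the process, and from the revealed phases in the second half (Lemma~\ref{LemSmooth}).
\end{enumerate}

\section{Gaussian Blocks of Kac's Walk}\label{SecBlocks}

A \emph{frame}\footnote{These are usually called Parseval frames.} is a sequence $x=(x_1,\dots,x_n)$ in $\C^k$ with $\sum_ix_ix_i^*=\Id$. Call it \emph{$K$-flat} if $\|x_i\|^2\le K/n$ for all $i$; this forces $K\ge k$. Set
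\[
Q(x)=n\sum_{i\ne j}|x_i^*x_j|^4 .
\]
The main work in this section is to prove the following central limit theorem. We identify $\C^k\otimes\C^k$ with $k\times k$ matrices.

\begin{theorem}[Randomly Paired Frames]\label{ThmFrames}
Let $n$ be even and let $x,y$ be $K$-flat frames, where $K^2\log^2n\le cn$ for a sufficiently small $c$. Let $\pi$ be a uniform permutation of $[n]$ and let $\xi_1,\dots,\xi_n$ be uniform on the unit circle, all independent. Then
\[
\TV\Big(\sqrt n\sum_{i=1}^n\xi_i\,y_{\pi(i)}\otimes x_i,\ \gamma_k\Big)\le C\Big(\frac{K^2}{n}+Q(x)+Q(y)\Big).
\]
\end{theorem}

\subsection{Notation and Basic Facts}

All our bounds are trivial for bounded $n$, so we assume that $n$ is large. We write $\|\cdot\|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix or tensor. When differentiating, we identify $\C^d$ with $\R^{2d}$, and $\langle\cdot,\cdot\rangle$ is the real inner product. The $\xi_t$ are always uniform phases, independent of each other and of everything else. We write $G_\Sigma$ for a circularly symmetric complex Gaussian vector with covariance $\Sigma$, drawn independently given $\Sigma$. Finally,
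\[
J=\lceil\log n\rceil .
\]

We use Freedman's inequality for matrices \cite[Theorem~1.2]{Tro11}. It implies that a Hermitian $d\times d$ martingale starting at $0$, with increments of operator norm at most $R$ and predictable quadratic variation at most $\sigma^2\Id$, ends with operator norm at least $u$ with probability at most $2d\exp(-u^2/(2\sigma^2+2Ru/3))$.

\begin{lemma}\label{LemConc}
Let $M_t$ be $d\times d$ matrices with $0\preceq M_t\preceq R\,\Id$.
\begin{enumerate}
\item[(a)] If the $M_t$ are adapted and $\sum_t\E_{t-1}M_t\preceq\mu\,\Id$ almost surely, then for $0<\epsilon\le1$,
\[
\PP\Big[\big\|\textstyle\sum_t(M_t-\E_{t-1}M_t)\big\|_{\mathrm{op}}\ge\epsilon\mu\Big]\le2d\,e^{-\epsilon^2\mu/(3R)}.
\]
\item[(b)] If $M_1,\dots,M_n$ are deterministic with sum $M\preceq2\,\Id$, and $A\subset[n]$ is a uniform subset of size $n/2$, then $\sum_{t\in A}M_t\succeq M/2-\Id/8$ except with probability $2d(n+1)e^{-1/(192R)}$.
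\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use $M_t^2\preceq RM_t$ and take $\sigma^2=R\mu$. For (b), keep each index independently with probability $1/2$ and apply (a) with $\mu=1$ and $\epsilon=1/8$. Then condition on keeping exactly $n/2$ indices, an event of probability at least $1/(n+1)$.
\end{proof}

A \emph{test function} is a smooth $\varphi:\C^d\to[-1,1]$ with bounded derivatives of every order. We call a smooth bounded function $F$ \emph{regular} if
\begin{equation}\label{EqRegular}
\sup_z\|\nabla^jF(z)\|\le(C_0j)^{j/2}\qquad\text{for }1\le j\le2J,
\end{equation}
where $C_0$ is a universal constant fixed in Appendix~\ref{AppSmooth}. An average of translates of a regular function is regular. That appendix proves the following lemma.

\begin{lemma}[Smoothing]\label{LemSmooth}
Let $d\le n$ and let $\varphi$ be a test function on $\C^d$.
\begin{enumerate}
\item[(a)] The function $z\mapsto\E\varphi(z+G_{\Id/32})$ is regular.
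\item[(b)] Let $(a_s)$ be finitely many fixed vectors with $\|a_s\|^2\le c/\log^2n$, for a sufficiently small $c$. Suppose there are $2J$ disjoint sets of indices, on each of which $\sum a_sa_s^*\succeq\Id/(256J)$. Then $z\mapsto\E\varphi(z+\sum_s\xi_sa_s)$ is uniformly within $n^{-3}$ of a regular function.
\end{enumerate}
\end{lemma}

\subsection{Replacing Phases by Gaussians}

\begin{prop}[Replacement]\label{PropReplace}
Let $n$ be even, $d\le n$ and $\delta\le c/\log^2n$, for a sufficiently small $c$. Let $a_t\in\C^d$ and $\Sigma_t\succeq0$ be adapted to a filtration $(\F_t)_{t=0}^n$, with $\Sigma_0$ deterministic and $\Sigma_n=0$. Put $B_t=a_ta_t^*$ and $\Delta_t=\Sigma_t-\Sigma_{t-1}$. Assume:
\begin{enumerate}
\item[(i)] $\E_{t-1}B_t=-\E_{t-1}\Delta_t=\Sigma_{t-1}/(n-t+1)$, and $\|B_t\|,\|\Delta_t\|\le\delta$.
\item[(ii)] There are $\F_{t-1}$-measurable $\eta_t$ such that $\|\E_{t-1}[B_t^{\otimes p}\otimes\Delta_t^{\otimes q}]\|\le\delta^{p+q-2}\eta_t$ whenever $p+q\ge2$.
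\item[(iii)] We have $\Sigma_t\preceq2\,\Id$ for all $t\le n/2$. With probability at least $1-n^{-4}$, also $\Sigma_t\succeq\Id/16$ for all $t\le n/2$.
\end{enumerate}
Then
\[
\TV\Big(\sum_{t=1}^n\xi_ta_t,\ G_{\Sigma_0}\Big)\le C\sum_{t=1}^n\E\eta_t+Cn^{-2}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the first half supplies smoothness.} Choose $2J$ disjoint intervals of length $b=\lfloor n/(4J)\rfloor\ge n/(8J)$ in $\{1,\dots,n/2\}$. On each interval, $\sum\E_{t-1}B_t\preceq\mu\,\Id$ with $\mu=4b/n$. On the event in (iii), this sum is also at least $(\mu/64)\Id$. Apply Lemma~\ref{LemConc}(a) with $\epsilon=1/128$, and note that $\mu/\delta\ge(\log n)/(4c)$. We find that the event
\[
\mathcal G=\Big\{\textstyle\sum B_t\succeq\Id/(256J)\text{ on each of the $2J$ intervals}\Big\}\in\F_{n/2}
\]
has probability at least $1-n^{-3}$.

\emph{Step 2: one replacement.} Fix $t$, condition on $\F_{t-1}$, and drop the subscript from $a_t,B_t,\Delta_t$. Let $F$ be a fixed regular function, and let $\Sigma\succeq0$ be a fixed matrix with $\Sigma+\Delta\succeq0$ almost surely. We claim that
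\begin{equation}\label{EqOneStep}
\big|\E F(\xi a+G_{\Sigma+\Delta})-\E F(G_\Sigma)\big|\le C\eta_t+n^{-3}.
\end{equation}

For Hermitian $M$, let $M_\R$ be its matrix as a symmetric operator on $\R^{2d}$, so that $\|M_\R\|=\sqrt2\|M\|$. Define the differential operator $\partial_M=\frac14\langle M_\R,\nabla^2\rangle$. Gaussian interpolation gives
\[
\frac{d}{ds}\E F(G_{\Sigma+s\Delta})=\E\,\partial_\Delta F(G_{\Sigma+s\Delta})
\]
for fixed $\Delta$ and $s\in[0,1]$. In terms of directional derivatives, $\partial_B=\frac14(\partial_a^2+\partial_{\mathrm ia}^2)$. Averaging over the phase therefore gives $\E_\xi\,\partial_{\xi a}^{2p}=\binom{2p}{p}\partial_B^p$, while odd powers average to zero.

For fixed $(a,\Delta)$, expand first in $\xi a$, with a remainder of order $2J$. Then expand the term containing $\partial_B^p$ in $s$, with a remainder of order $J-p$. This gives
\begin{equation}\label{EqTaylor}
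\E F(\xi a+G_{\Sigma+\Delta})=\sum_{p+q<J}\frac{\E\,\partial_B^p\partial_\Delta^qF(G_\Sigma)}{(p!)^2\,q!}+\mathcal R,
\end{equation}
where, by \eqref{EqRegular} and (i),
\[
|\mathcal R|\le\sum_{p+q=J}\frac{(2C_0J)^J\delta^J}{p!\,q!}\le(4eC_0\delta)^J\le n^{-3}.
\]

Now average \eqref{EqTaylor} over $(a,\Delta)$. The term $p=q=0$ is $\E F(G_\Sigma)$. The two terms with $p+q=1$ cancel by (i). A term with $p+q=r\ge2$ pairs $B^{\otimes p}\otimes\Delta^{\otimes q}$ with the fixed tensor $\E\nabla^{2r}F(G_\Sigma)$, after the contraction $M\mapsto M_\R/4$ is applied in each factor. By (ii) and \eqref{EqRegular}, these terms contribute at most
\[
\sum_{r\ge2}\frac{2^r}{r!}(2C_0r)^r\delta^{r-2}\eta_t\le\sum_{r\ge2}(4eC_0)^r\delta^{r-2}\eta_t\le C\eta_t .
\]
This proves \eqref{EqOneStep}.

\emph{Step 3: telescoping.} Fix a test function $\varphi$ and put $Z_t=\sum_{s\le t}\xi_sa_s+G_{\Sigma_t}$. We compare $\varphi(Z_t)$ with $\varphi(Z_{t-1})$ conditionally on $\F_{t-1}$.

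Suppose $t\le n/2$ and $\Sigma_{t-1}\succeq\Id/16$. Take
\[
\Sigma=\Sigma_{t-1}-\Id/32,\qquad F(z)=\E\Big[\varphi\Big(z+\sum_{s<t}\xi_sa_s+G_{\Id/32}\Big)\Bigm|\F_{t-1}\Big].
\]
Then $F$ is regular by Lemma~\ref{LemSmooth}(a), and $\Sigma+\Delta_t\succeq0$ because $\delta\le1/32$.

Suppose instead that $t>n/2$ and $\mathcal G$ holds. Take $\Sigma=\Sigma_{t-1}$, and define $F$ in the same way but without $G_{\Id/32}$. By Lemma~\ref{LemSmooth}(b), $F$ is within $n^{-3}$ of a regular function.

In each case the required event is $\F_{t-1}$-measurable and fails with probability at most $n^{-3}$. So \eqref{EqOneStep} gives $|\E\varphi(Z_t)-\E\varphi(Z_{t-1})|\le C\E\eta_t+Cn^{-3}$. Sum over $t$ and take the supremum over $\varphi$.
\end{proof}

\subsection{From Flat Frames to Gaussian Blocks}

\begin{proof}[Proof of Theorem~\ref{ThmFrames}]
Let $(i_t)$ and $(j_t)$ be independent uniform orderings of $[n]$, and let $\F_t$ be generated by their first $t$ terms. Put $a_t=\sqrt n\,y_{j_t}\otimes x_{i_t}$. The sum in the theorem has the law of $\sum_t\xi_ta_t$.

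Write $u_i=x_ix_i^*$ and $w_j=y_jy_j^*$. Set $\Sigma_n=0$ and
\[
\Sigma_t=\frac{n}{n-t}\Big(\sum_{s>t}w_{j_s}\Big)\otimes\Big(\sum_{s>t}u_{i_s}\Big)\qquad(0\le t<n).
\]
Then $\Sigma_0=\Id$. We verify the hypotheses of Proposition~\ref{PropReplace} with $d=k^2$ and $\delta=7K^2/n$.

For (iii), the upper bound is immediate. By Lemma~\ref{LemConc}(b), both sums in the definition of $\Sigma_{n/2}$ are at least $\Id/4$, except with probability $n^{-4}$. The sums are larger for smaller $t$, which gives the lower bound.

For (i), condition on $\F_{t-1}$ and put $m=n-t+1$. The indices $i=i_t$ and $j=j_t$ are independent, and each is uniform on its $m$ unused values. Let $\bar u$ and $\bar w$ be the conditional means of $u_i$ and $w_j$. Then $\Sigma_{t-1}=nm\,\bar w\otimes\bar u$ and $B_t=n\,w_j\otimes u_i$. For $m\ge2$,
\begin{equation}\label{EqDelta}
\Delta_t=\frac{n}{m-1}\big(m\,\bar w\otimes\bar u-m\,w_j\otimes\bar u-m\,\bar w\otimes u_i+w_j\otimes u_i\big),
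\end{equation}
and $\Delta_t=-B_t$ for $m=1$. The identities in (i) follow. So do the norm bounds, because the absolute values of the coefficients in \eqref{EqDelta} sum to at most $7n$.

For (ii), let $i'$ be a conditionally independent copy of $i$. Since $\Tr(u_iu_{i'})=|x_i^*x_{i'}|^2$,
\[
\mu_r:=\big\|\E_{t-1}u_i^{\otimes r}\big\|=\big(\E_{t-1}|x_i^*x_{i'}|^{2r}\big)^{1/2}.
\]
Jensen's inequality gives $\mu_\alpha\le\mu_r^{\alpha/r}$ for $\alpha\le r$. Flatness gives $\mu_r\le(K/n)^{r-2}\mu_2$ for $r\ge2$. Define $\nu_r$ from $y$ in the same way.

Let $r=p+q\ge2$ and expand each factor $\Delta_t$. Up to reordering of tensor factors, $\E_{t-1}[B_t^{\otimes p}\otimes\Delta_t^{\otimes q}]$ becomes a linear combination of tensors
\[
\E_{t-1}[w_j^{\otimes\alpha'}]\otimes\bar w^{\otimes(r-\alpha')}\otimes\E_{t-1}[u_i^{\otimes\alpha}]\otimes\bar u^{\otimes(r-\alpha)},
\]
with coefficients of total absolute value at most $(7n)^r$. Each such tensor has norm $\nu_{\alpha'}\nu_1^{r-\alpha'}\mu_\alpha\mu_1^{r-\alpha}\le\nu_r\mu_r$. Hence (ii) holds with
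\[
\eta_t=49n^2\mu_2\nu_2\le25n^2(\mu_2^2+\nu_2^2).
\]

The unused indices form a uniform subset of size $m$. Separating the cases $i=i'$ and $i\ne i'$ gives
\[
\E\mu_2^2\le\frac1m\Big(\frac Kn\Big)^4+\frac{m-1}{m\,n(n-1)}\sum_{i\ne i'}|x_i^*x_{i'}|^4\le\frac1m\Big(\frac Kn\Big)^4+\frac{Q(x)}{n^3}.
\]
Summing over $m$, we obtain
\[
\sum_t\E\eta_t\le50\Big(\frac{K^2}{n}\Big)^2(1+\log n)+25\big(Q(x)+Q(y)\big).
\]
Since $K^2\log n\le n$, Proposition~\ref{PropReplace} finishes the proof.
\end{proof}

To apply this to a network, write $U=U_2U_1$, where $U_1$ consists of the first $\lfloor T/2\rfloor$ layers. By unitarity, the vectors
\begin{equation}\label{EqFrames}
x_i=\big((U_1)_{ib}\big)_{b\in I},\qquad y_i=\big((U_2)_{ai}\big)_{a\in S}
\end{equation}
form two frames. The next lemma is proved in Appendix~\ref{AppBurn}. It also covers the \emph{butterfly network}, in which $n=2^L$, the modes are $L$-bit strings, layer $t$ pairs the strings differing only in bit $t\bmod L$, and the gates are independent and Haar.

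\begin{lemma}[Burn-in]\label{LemBurn}
Consider the Kac network or the butterfly network of depth $T\ge60\log n$, and fix $I$ and $S$. With probability at least $1-4n^{-2}$, both frames in \eqref{EqFrames} are $C\bar k$-flat. Moreover, $\E Q(x)+\E Q(y)\le Ck^2/n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{ThmHiding}]
Let $\Xi=\mathrm{diag}(\xi_i)$, and let $\Pi$ be the matrix of an independent uniform permutation $\pi$, so that $\Pi e_i=e_{\pi(i)}$. The law of a layer is unchanged by multiplication by a diagonal unitary, and by conjugation by a permutation. Hence $U$ has the law of $\Pi^{-1}U_2\Pi\Xi U_1$.

The $(S,I)$ block of this matrix is the $(\pi(S),I)$ block of $U_2\Pi\Xi U_1$. Since $S$ is uniform, $\pi(S)$ is uniform and independent of $\pi$. Therefore
\[
\sqrt n\,U_{S,I}\overset{d}{=}\sqrt n\sum_i\xi_i\,y_{\pi(i)}\otimes x_i,
\]
with $(\pi,\xi)$ independent of the frames. Condition on the frames, apply Theorem~\ref{ThmFrames} when they are flat, and average using Lemma~\ref{LemBurn}. This proves the first claim.

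By conjugation invariance, $U_{S,I}$ has the same law for all fixed $S$ disjoint from $I$. A uniform $S$ meets $I$ with probability at most $k^2/n$, so the second claim follows.
\end{proof}

\section{Proof of Our Main Theorem (Theorem~\ref{ThmMain})}\label{SecMain}

The argument is that of \cite{AA13}, except for the planting step. There, planting uses the explicit density of a Haar block, and we have no such formula. We use two standard algorithms, both randomized, with an $\mathsf{NP}$ oracle, and with running time polynomial in the input size and $1/\beta$.
\begin{itemize}
\item \emph{Approximate counting}~\cite{Sto85}: estimate the acceptance probability of a Boolean circuit within a factor $1\pm\beta$, with failure probability at most $\beta$.
\item \emph{Witness sampling}~\cite{JVV86}: sample an accepted input of a satisfiable circuit, from a law within total variation distance $\beta$ of uniform.
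\end{itemize}
Let $\tau$ be the hiding error from Theorem~\ref{ThmHiding}. We may assume $\beta\le\varepsilon/2$.

\paragraph{A Random Outcome.}
Let $\omega$ consist of a uniform description and an independent uniform $S$. Let $U$ be the described network, and put $Z(\omega)=\sqrt n\,U_{S,I}$, $p=p_U(S)$ and $q=q_U(S)$. By \eqref{EqPer}, $n^kp=|\Per Z(\omega)|^2$. Since $k^2\le n$, we have $n^k/\binom nk\le2\,k!$. The sampler does not see $S$, so
\[
\E\,n^k|p-q|\le4\beta\,k!,\qquad\E\,n^kq\le2\,k!.
\]
Let $\tilde q(\omega)$ be the estimate of $q$ given by approximate counting. Markov's inequality yields
\begin{equation}\label{EqIdeal}
\PP\Big[\big|n^k\tilde q(\omega)-|\Per Z(\omega)|^2\big|>\tfrac12\varepsilon k!\Big]\le\beta+\frac{12\beta}{\varepsilon}.
\end{equation}

\paragraph{Rounding.}
Let $[G]$ denote $G$ with all real and imaginary parts rounded down to multiples of $2^{-n}$. Define $\widehat Z(\omega)$ by computing $Z(\omega)$ to accuracy $2^{-3n}$, with a fixed polynomial-time algorithm, and then rounding in the same way.

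Couple $\omega$ with an untruncated Kac network, whose rescaled block we call $Z^\circ$. Then $\|Z(\omega)-Z^\circ\|\le\mathrm{poly}(n)\,2^{-n^2/2}$. So $\widehat Z(\omega)=[Z^\circ]$ unless some real coordinate of $Z^\circ$ is within $2^{-2n}$ of a multiple of $2^{-n}$. For a Gaussian matrix this has probability $O(k^22^{-n})=O(\beta)$. Using Theorem~\ref{ThmHiding} twice, we get
\begin{equation}\label{EqRounded}
\TV\big(\widehat Z(\omega),[G]\big)\le2\tau+C\beta .
\end{equation}

\paragraph{Planting.}
Given $G$, the algorithm uses witness sampling to draw $\omega'$ from the set $\{\omega:\widehat Z(\omega)=[G]\}$, and outputs $n^k\tilde q(\omega')$. If no witness is found, it outputs $0$.

Conditionally on $\widehat Z(\omega)$, a uniform $\omega$ is uniform on the corresponding set. By \eqref{EqRounded}, the pair $([G],\omega')$ is thus within total variation distance $2\tau+C\beta$ of $(\widehat Z(\omega),\omega)$. By \eqref{EqIdeal}, except with probability $C(\tau+\beta/\varepsilon)$, we have $\widehat Z(\omega')=[G]$ and the output is within $\varepsilon k!/2$ of $|\Per Z(\omega')|^2$.

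In that case, the entries of $G$ and $Z(\omega')$ differ by $O(2^{-n})$ and have modulus at most $2\sqrt n$. Since $k\log n\le\sqrt n$,
\[
\big||\Per G|^2-|\Per Z(\omega')|^2\big|\le2^{-n+O(k\log n)}\le\beta\le\tfrac12\varepsilon k!.
\]
This proves the error bound.

For the last claim, given $(k,\varepsilon,\eta)$, take $\beta=\varepsilon\eta/(2C)$. Take the least even $n$ satisfying \eqref{EqRange}, $C\bar k^2/n\le\eta/2$ and $2^{-n/2}\le\beta$. Both $n$ and $1/\beta$ are polynomial in $k$, $1/\varepsilon$ and $1/\eta$. \qed

\section{An Application to Structured Networks}\label{SecStructured}

Let $n=2^L$, and let $H$ be the normalized Walsh--Hadamard matrix, a network of depth $L$. With $\Pi$ and $\Xi$ as above, the \emph{Hadamard network} is $(\Pi^{-1}H\Pi)\,\Xi H$. It has depth $2L$, and all its gates are balanced beam splitters up to phases.

\begin{theorem}\label{ThmStructured}
\leavevmode
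\begin{enumerate}
\item[(a)] If \eqref{EqRange} holds, the Hadamard network with a uniformly random input $I$ hides with error $Ck^2/n$.
\item[(b)] For the butterfly network of depth $T\ge60\log n$ and all fixed $S,I$, we have $\TV(\sqrt n\,U_{S,I},\gamma_k)\le C\bar k^2/\sqrt n$.
\end{enumerate}
\end{theorem}

Section~\ref{SecMain} used only the hiding bound and the fact that a block is efficiently computable from a description. So Theorem~\ref{ThmMain} holds for both ensembles, with $\bar k^2/n$ replaced by the hiding error. For the Hadamard network, the description consists of $I$, $\pi$ and the truncated phases.

\begin{proof}
(a) As in the proof of Theorem~\ref{ThmHiding}, the block has the form in Theorem~\ref{ThmFrames}, with $U_1=U_2=H$ in \eqref{EqFrames}. Both frames are $k$-flat. For $i\ne j$, the number $n\,x_i^*x_j$ is a sum of $k$ samples without replacement from a balanced list of signs. By Hoeffding's comparison \cite[Theorem~4]{Hoe63}, its fourth moment is at most that for sampling with replacement, and hence at most $3k^2$. Thus $\E Q(x)\le3k^2/n$, and the same holds for $y$.

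(b) We may assume $\bar k^2\le c\sqrt n$. By phase invariance, the rescaled block has the law of $\sum_i\xi_ia_i$, where $a_i=\sqrt n\,y_i\otimes x_i$. Let $\Sigma=\sum_ia_ia_i^*$. The two frames are independent, and $\sum_{i,j}|y_i^*y_j|^2=k$. Lemma~\ref{LemSecond} therefore gives $\E\Tr\Sigma=k^2$ and
\[
\E\|\Sigma-\Id\|^2=n^2\sum_{i,j}\E|x_i^*x_j|^2\,\E|y_i^*y_j|^2-k^2\le\frac{Ck^4}{n}+n^2\Big(\frac k{n^2}+\frac{Ck}{n^3}\Big)k-k^2\le\frac{Ck^4}{n}.
\]
So, except with probability $Ck^4/n$, both frames are $C\bar k$-flat and $\|\Sigma-\Id\|\le1/2$. Condition on such frames.

Put the $a_i$ in uniformly random order, and apply Proposition~\ref{PropReplace} with $\Sigma_t=\sum_{s>t}a_sa_s^*$ and $\delta=C\bar k^2/n$. This is allowed because $\delta\log^2n\le C\bar k^4/n$. Here $\Delta_t=-B_t$, so (i) holds, and (ii) holds with $\eta_t=\delta^2$. Lemma~\ref{LemConc}(b) gives (iii). Hence the block is within distance $Cn\delta^2\le C\bar k^4/n$ of $G_\Sigma$.

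Finally, the relative entropy of $G_\Sigma$ with respect to $G_{\Id}$ is $\Tr(\Sigma-\Id-\log\Sigma)\le\|\Sigma-\Id\|^2$. By Pinsker's inequality, $\TV(G_\Sigma,G_{\Id})\le\|\Sigma-\Id\|$. Averaging over the frames completes the proof.
\end{proof}

\section{Open Questions}

\subsection{Immediate Open Questions}

\begin{itemize}
\item Does Theorem~\ref{ThmHiding} hold for all $k=o(\sqrt n)$? The factor $\log^2n$ in \eqref{EqRange} comes from Lemma~\ref{LemSmooth}. We use about $\log n$ groups of phases, and matrix concentration costs a logarithm in each.
\item Does the butterfly network hide when $n=k^2\,\mathrm{polylog}(k)$? It lacks the permutation symmetry that we used to average the covariance.
\item When $k^2\gg n$, a Haar block is no longer Gaussian. Is a block of the Kac network close in total variation to a \emph{Haar} block at depth $(k^2/n)\,\mathrm{polylog}(n)$?
\end{itemize}

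\subsection{Photon Loss}

At logarithmic depth and a small constant loss rate per layer, polynomially many photons survive. This avoids the simulation result of \cite{GRS19}, but most photons are still lost, and our theorems say nothing about the resulting distribution. Proving hardness in that setting would require a reduction that tolerates this much loss.

\appendix

\section{Burn-in Estimates}\label{AppBurn}

Throughout this appendix, $V$ is either $U_1^\top$ or $U_2$. It is a network with independent Haar gates and depth at least $29\log n$. In the Kac case its matchings are independent and uniform. In the butterfly case, any $L$ consecutive layers use all $L$ bits.

\subsection{Burn-in for One Column}

\begin{lemma}\label{LemOneCol}
For every unit vector $z\in\C^n$, the vector $Vz$ can be coupled to a uniform unit vector $v'$ so that $\E\|Vz-v'\|^2\le n^{-4}$.
\end{lemma}

\begin{proof}
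Run two vectors $v_t,v_t'$ through the same matchings, starting from $z$ and from a uniform unit vector. A Haar gate sends a pair of coordinates to its length times a uniform unit vector of $\C^2$. Use the same unit vector for both copies. Then $v_t'$ remains uniform.

Put $D_t(i)=|v_t(i)|^2-|v_t'(i)|^2$, so that $\sum_iD_t(i)=0$ and $\|D_t\|^2\le2$. After the first layer, corresponding coordinates have the same phase. Hence
\begin{equation}\label{EqHellinger}
\|v_t-v_t'\|^2\le\sum_i|D_t(i)|\le\sqrt n\,\|D_t\|.
\end{equation}

A gate on $\{i,j\}$ splits $D(i)+D(j)$ in proportions $s$ and $1-s$, with $s$ uniform in $[0,1]$. Thus $D_t=A_tD_{t-1}+N_t$, where $A_t$ averages within pairs and
\[
N_t=\sum_{\{i,j\}}\big(s_{ij}-\tfrac12\big)\big(D_{t-1}(i)+D_{t-1}(j)\big)(e_i-e_j).
\]
With $\epsilon_t=\E\|A_tD_{t-1}\|^2$, this gives $\E\|N_t\|^2=\epsilon_t/3$ and $\E\|D_t\|^2=4\epsilon_t/3$.

For a uniform matching, $\epsilon_t=\frac12(1-\frac1{n-1})\E\|D_{t-1}\|^2$. Hence $\E\|D_t\|^2\le2(2/3)^t$.

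For the butterfly, write
\[
A_tD_{t-1}=A_t\cdots A_1D_0+\sum_{r=1}^{t-1}A_t\cdots A_{t-r+1}N_{t-r}.
\]
The first term vanishes for $t\ge L$. The contributions of distinct gates are orthogonal in $L^2$. If $\{i,j\}$ is a pair of layer $t-r$, the next $r$ averagings multiply $\|e_i-e_j\|^2$ by $2^{-r}$ when $r<L$, and by $0$ otherwise. So $\epsilon_t\le\frac13\sum_{r=1}^{t-1}2^{-r}\epsilon_{t-r}$ for $t\ge L$. Since $\epsilon_t\le2$ always, induction gives $\epsilon_t\le2(2/3)^{t-L}$.

In both cases $\E\|D_t\|^2\le3n(2/3)^t$. By \eqref{EqHellinger}, $\E\|v_t-v_t'\|^2\le\sqrt3\,n(2/3)^{t/2}$, which is at most $n^{-4}$ for $t\ge29\log n$.
\end{proof}

\subsection{Burn-in for Frames}

As in the burn-in argument of \cite{PSV26}, we view a row of $k$ columns as the projection of one column of the transposed network. For a unit vector $z\in\C^n$, let
\[
f(z)=\Big\|\sum_iz_ix_i\Big\|^2-\frac kn=\|P_IU_1^\top z\|^2-\frac kn,
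\]
where $P_I$ is the coordinate projection. The frame $y$ is handled identically using $P_SU_2z$, so we discuss only $x$.

For a uniform unit vector $v'$, the variable $\zeta=\|P_Iv'\|^2$ has the $\mathrm{Beta}(k,n-k)$ law. We use the standard facts
\[
\E\zeta=\frac kn,\qquad\mathrm{Var}\,\zeta\le\frac k{n^2},\qquad\E\Big(\zeta-\frac kn\Big)^4\le\frac{Ck^2}{n^4},\qquad\PP\Big[\zeta>\frac{C\bar k}{n}\Big]\le n^{-3}.
\]
They follow by writing $\zeta$ as the sum of the first $k$ of $n$ independent exponential variables, divided by the total, which is independent of $\zeta$.

\begin{proof}[Proof of Lemma~\ref{LemBurn}]
Apply Lemma~\ref{LemOneCol} with $z=e_i$. Then $\|x_i\|^2\le2\zeta+2\|Vz-v'\|^2$, and $\|Vz-v'\|^2\le1/n$ except with probability $n^{-3}$. A union bound over $i$ and the two frames gives flatness.

For any unit $z$, the coupling gives
\begin{equation}\label{EqCoupleBeta}
|f(z)-(\zeta-k/n)|\le2\|Vz-v'\|.
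\end{equation}
Since $\E\|Vz-v'\|^4\le4n^{-4}$, we get $\E f(z)^4\le Ck^2/n^4$. For $i\ne j$ and $\theta\in\{\pm1,\pm\mathrm i\}$,
\begin{equation}\label{EqPolar}
f\Big(\frac{e_i+\theta e_j}{\sqrt2}\Big)=\frac{f(e_i)+f(e_j)}2+\mathrm{Re}(\theta\,x_i^*x_j).
\end{equation}
Therefore $\E|x_i^*x_j|^4\le Ck^2/n^4$, and $\E Q(x)\le Ck^2/n$.
\end{proof}

\subsection{Second Moments for the Butterfly}

\begin{lemma}\label{LemSecond}
For the butterfly network of depth $T\ge60\log n$ and $i\ne j$,
\[
\E\|x_i\|^2=\frac kn,\qquad\E\|x_i\|^4\le\frac{Ck^2}{n^2},\qquad\E|x_i^*x_j|^2\le\frac k{n^2}+\frac{Ck}{n^3}.
\]
The same estimates hold for $y$.
\end{lemma}

\begin{proof}
In expectation, a layer averages the squared moduli within pairs, and $L$ layers make them uniform. This gives the first identity. By \eqref{EqCoupleBeta} and Cauchy--Schwarz, $\E f(z)^2=\mathrm{Var}\,\zeta+O(k/n^3)$ for every unit $z$. This gives the second estimate. Squaring \eqref{EqPolar} and averaging over $\theta$, it also gives
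\begin{equation}\label{EqSym}
\E f(e_i)f(e_j)+\E|x_i^*x_j|^2=\mathrm{Var}\,\zeta+O(k/n^3)\le\frac k{n^2}+\frac{Ck}{n^3}.
\end{equation}

We need a second relation between these two expectations. By the Cauchy--Binet formula,
\begin{equation}\label{EqMinors}
\|x_i\|^2\|x_j\|^2-|x_i^*x_j|^2=\sum_{\{b,b'\}\subset I}\big|\det V_{\{b,b'\},\{i,j\}}\big|^2 .
\end{equation}
Expand each minor through the layers by Cauchy--Binet again. Independent uniform phases may be inserted between layers, so all cross terms have mean zero. The expectation of \eqref{EqMinors} is thus the probability that two tokens started at $i,j$ both end in $I$, under the following rule. Tokens at different gates resample the current bit independently, and tokens at the same gate stay put. The uniform law on pairs of distinct modes is stationary.

We bound the mixing time of the tokens as in \cite{MRS09}. At each layer, given the past, they agree in the updated bit with probability at most $1/2$. To share a gate at a layer $t>L$, they must have agreed at each of the previous $L-1$ layers, which has probability at most $2/n$. Two copies using the same coins therefore coincide after $2L$ layers, except with probability $4L/n$. The depth is at least $8L$, so the final law is within $(4L/n)^4\le Cn^{-3}$ of uniform.

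The expectation of \eqref{EqMinors} is then at least $k(k-1)/n^2-Cn^{-3}$. Equivalently,
\[
\E f(e_i)f(e_j)-\E|x_i^*x_j|^2\ge-\frac k{n^2}-\frac C{n^3}.
\]
Subtracting this from \eqref{EqSym} proves the third estimate.
\end{proof}

\section{Smoothing Estimates}\label{AppSmooth}

Say that a random vector $W\in\R^{2d}$ has \emph{information at most $\Lambda$} if there is a random vector $\rho$ on the same probability space such that
\begin{equation}\label{EqScore}
\E\nabla\varphi(W)=\E[\varphi(W)\rho]\quad\text{for all test functions }\varphi,\qquad\E\rho\rho^\top\preceq\Lambda\,\Id.
\end{equation}
We call $\rho$ a \emph{score}. Taking $\varphi=1$ shows that $\E\rho=0$.

\subsection{One Derivative from One Group of Phases}

\begin{lemma}\label{LemPhases}
Let $a_t\in\C^d$ satisfy $\sum_ta_ta_t^*\succeq\lambda\,\Id$ and $\|a_t\|^2\le\delta$. Suppose that $\tau:=4d\,e^{-\lambda/(24\delta)}\le1/2$. Then $W=\sum_t\xi_ta_t$ is within total variation distance $\tau$ of a vector with information at most $C/\lambda$.
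\end{lemma}

\begin{proof}
Multiply the $a_t$ by $(\sum_ta_ta_t^*)^{-1/2}$. Undoing this change multiplies a score by the same matrix. So it suffices to treat the case $\sum_ta_ta_t^*=\Id$ and $\|a_t\|^2\le\delta/\lambda\le1$, and to obtain information at most $C$.

Write $\xi_t=e^{\mathrm i\phi_t}$ and $\partial_t=\partial/\partial\phi_t$. Put $w_t=\xi_ta_t$ and $b_t=\mathrm i\xi_ta_t$, viewed in $\R^{2d}$. These two vectors are orthogonal, and
\[
\partial_tW=b_t,\qquad\partial_tb_t=-w_t,\qquad\langle w_t,z\rangle^2+\langle b_t,z\rangle^2=|a_t^*z|^2 .
\]
The matrix $\Gamma=\sum_tb_tb_t^\top$ has mean $\Id/2$. By Lemma~\ref{LemConc}(a), $\lambda_{\min}(\Gamma)\ge1/4$ except with probability $\tau$.

For a unit vector $z$ we have $|\partial_t\langle z,\Gamma z\rangle|\le|a_t^*z|^2$, and these bounds sum to $1$. Hence $\lambda_{\min}(\Gamma)$ is a $1$-Lipschitz function of $\phi$. Define the $8$-Lipschitz cutoff
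\[
\chi=\min\big(1,(8\lambda_{\min}(\Gamma)-1)_+\big).
\]
Reweight the law of $\phi$ by $\chi^2/\E\chi^2$. This changes the law by at most $\tau$ in total variation, and $\E\chi^2\ge1/2$.

Fix $u\in\R^{2d}$. Where $\chi>0$, put $v=\Gamma^{-1}u$ and $h_t=\langle b_t,v\rangle$, so that $\sum_th_tb_t=u$. The vector field $\chi h$, extended by zero, is Lipschitz on the torus. Integration by parts gives
\[
\E[\chi^2\langle u,\nabla\varphi(W)\rangle]=\sum_t\E[\chi^2h_t\,\partial_t(\varphi(W))]=-\E[\varphi(W)\dv(\chi^2h)].
\]
Since $h$ is linear in $u$, the formula $\langle\rho,u\rangle=-\chi^{-2}\dv(\chi^2h)$ defines a score for the reweighted law. Its second moment in direction $u$ is at most
\begin{equation}\label{EqScoreMoment}
2\,\E\big(\dv(\chi h)+\langle\nabla\chi,h\rangle\big)^2 .
\end{equation}

Every Lipschitz vector field $X$ on the torus satisfies $\E(\dv X)^2\le\E\|DX\|^2$, by Parseval's identity and Cauchy--Schwarz in each Fourier mode. It remains to bound $\|h\|$ and $\|Dh\|$ for a unit vector $u$, on the set where $\Gamma\succeq\Id/8$. There $\|v\|\le8$ and $\|h\|^2=\langle u,\Gamma^{-1}u\rangle\le8$. Differentiating,
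\[
\partial_sh_t=-\mathbf 1_{s=t}\langle w_t,v\rangle+\langle b_t,\Gamma^{-1}z_s\rangle,\qquad z_s=\langle b_s,v\rangle w_s+\langle w_s,v\rangle b_s .
\]
The squares of the first terms sum to at most $\|v\|^2$. The squares of the second terms sum to
\[
\sum_s\langle z_s,\Gamma^{-1}z_s\rangle\le8\sum_s\|a_s\|^2|a_s^*v|^2\le8\|v\|^2 .
\]
Thus $\|Dh\|\le C$, and \eqref{EqScoreMoment} is bounded by a universal constant.
\end{proof}

\subsection{Many Derivatives from Many Groups}

\begin{lemma}\label{LemMany}
Let $W$ be a sum of $2J$ independent vectors, each with information at most $C_0J$. For every test function $\varphi$, the function $F(z)=\E\varphi(z+W)$ is regular.
\end{lemma}

\begin{proof}
Fix $j\le2J$. Choose $j$ disjoint groups of summands, each of size $\lfloor2J/j\rfloor\ge J/j$, and let $\bar\rho_l$ be the average of the scores in group $l$. The scores are independent and centered, so $\E\bar\rho_l\bar\rho_l^\top\preceq C_0j\,\Id$.

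By \eqref{EqScore}, a derivative can be exchanged for the score of any one summand, and hence for the average score of a group. Doing this once in each group gives
\[
\nabla^jF(z)=\E\big[\varphi(z+W)\,\bar\rho_1\otimes\cdots\otimes\bar\rho_j\big].
\]
For any tensor $M$ of order $j$, independence gives $\E\langle M,\bar\rho_1\otimes\cdots\otimes\bar\rho_j\rangle^2\le(C_0j)^j\|M\|^2$. Since $|\varphi|\le1$, Cauchy--Schwarz proves \eqref{EqRegular}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemSmooth}]
Take $C_0=\max(128,256C)$, where $C$ is the constant of Lemma~\ref{LemPhases}.

(a) The vector $G_{\Id/32}$ is a sum of $2J$ independent Gaussians with real covariance $\Id/(128J)$. Each has information $128J$, so Lemma~\ref{LemMany} applies.

(b) Apply Lemma~\ref{LemPhases} to each of the $2J$ index sets, with $\lambda=1/(256J)$ and $\delta=c/\log^2n$. For small $c$ we have $\tau\le n^{-5}$. Replacing the $2J$ partial sums by the vectors that lemma provides changes the function by at most $4Jn^{-5}\le n^{-3}$. By Lemma~\ref{LemMany}, the new function is an average, over the remaining phases, of translates of a regular function.
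\end{proof}

\end{document}
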